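\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Restriction of eigenfunctions to geodesics near an arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $L^p$ norms of Dirichlet and Neumann eigenfunctions and spectral clusters on geodesic segments in a compact surface with smooth boundary, without assuming concavity.
The estimates of Burq-G\'erard-Tzvetkov hold for every boundary when $p>4$, and with a loss of $\la^\eps$ when $p\le4$.
There is no loss if the boundary is weakly concave, strictly convex, or real analytic.
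We construct a smooth planar domain whose spectral clusters show that the loss cannot be removed in general.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian surface with smooth boundary, and let $\Delta_g$ be its Dirichlet or Neumann Laplacian.
Write $\kappa$ for the geodesic curvature of $\del M$, with the sign that makes it positive for a disc.
Thus strict geodesic concavity means $\kappa<0$.
For $\la\ge2$ and $u$ in the domain of $\Delta_g$, put
\[
\|u\|_\la=\|u\|_{L^2(M)}+\la^{-1}\|(\Delta_g+\la^2)u\|_{L^2(M)}.
\]
This is comparable to $\|u\|_{L^2(M)}$ when $u$ is an eigenfunction of frequency $\la$.
The same is true when $u$ is a spectral cluster, that is, a combination of eigenfunctions with frequencies in $[\la,\la+1]$.

By a geodesic segment we mean a solution $\gamma$ of the geodesic equation which lies in $M$ and has length at most one.
It may end on the boundary, touch it, or run along it.
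We ask when
\begin{equation}\label{main}
\|u\|_{L^p(\gamma)}\le C\la^{\sigma(p)}\|u\|_\la,
\qquad
\sigma(p)=\begin{cases}\frac14&\text{if }2\le p\le4,\\ \frac12-\frac1p&\text{if }4\le p\le\infty,\end{cases}
\end{equation}
with $C$ independent of $u$, $\la$ and $\gamma$.

On closed surfaces, Burq-G\'erard-Tzvetkov \cite{BGT} proved \eqref{main} and showed that the exponents are optimal; see also \cite{Hu,R,Tacy,Tat}.
Ariturk \cite{A} proved it for Dirichlet eigenfunctions when $\kappa<0$, using the Melrose-Taylor parametrix.
A convex part of the boundary supports whispering gallery modes, which have size $\la^{1/3}$ in a layer of width $\la^{-2/3}$ and cause a loss in the $L^p(M)$ estimates \cite{SS}.
For a general boundary, Blair \cite{B} proved restriction estimates on smooth curves with exponent $\frac13$ for $p\le4$ and $\frac12-\frac2{3p}$ for $p\ge4$.
Christianson-Toth \cite{CT} considered the $L^2$ bound $\la^{1/4+\eps}$ for Neumann eigenfunctions on a flat edge of a planar domain with corners.
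Our first result says that on geodesic segments no smooth boundary changes the exponents.

\begin{Theorem}\label{th1}
For every smooth boundary, \eqref{main} holds when $4<p\le\infty$.
When $2\le p\le4$ and $\eps>0$, there is a constant $C_\eps$, independent of $u$, $\la$ and $\gamma$, such that
\[
\|u\|_{L^p(\gamma)}\le C_\eps\la^{\frac14+\eps}\|u\|_\la.
\]
\end{Theorem}

The factor $\la^\eps$ comes only from points where $\kappa$ vanishes to infinite order.

\begin{Theorem}\label{th2}
\textup{(a)} Assume $\kappa\le0$ in a neighborhood of each point where it vanishes to infinite order.
Then \eqref{main} holds for all $2\le p\le\infty$.

\textup{(b)} Assume only that $\del M$ is a finite union of arcs, on each of which $\kappa\ge0$ or $\kappa\le0$.
Then \eqref{main} holds for all $p\ne4$, and it holds for $p=4$ with an extra factor $(\log\la)^{1/4}$.
\end{Theorem}

Part (a) covers all weakly concave boundaries, all strictly convex boundaries, and all real analytic surfaces.

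On a broken geodesic of unit length with $N$ reflections, these theorems give the same bounds multiplied by $(N+1)^{1/p}$.
If $\kappa<0$ then $N$ is bounded, so we recover Theorem 1.1 of \cite{A}, now for both boundary conditions.
In general the dependence on $N$ is necessary.
In the disc, a broken geodesic with $N\approx\la^{1/3}$ stays in the whispering gallery layer, and the resulting $L^4$ bound $(N\la)^{1/4}$ is attained.

It is natural to expect \eqref{main} for all $p$ and all smooth boundaries.
This is false, even for one fixed segment.

\begin{Theorem}\label{th3}
For either boundary condition, there are a smooth bounded domain $M\subset\R^2$, a line segment $\gamma\subset M$ meeting $\del M$ only at one endpoint, and $L^2$ normalized spectral clusters $u_n$ with frequencies $\la_n\to\infty$ such that
\[
\la_n^{-1/4}\|u_n\|_{L^2(\gamma)}\to\infty.
\]
\end{Theorem}

So \eqref{main} holds on every compact surface with smooth boundary if and only if $p>4$.
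We leave two questions open.
We do not know whether the clusters in Theorem \ref{th3} can be replaced by individual eigenfunctions, or whether the logarithm in Theorem \ref{th2}(b) is needed.

The upper bounds use no parametrix.
We show that an approximate eigenfunction defined on one side of a geodesic extends across it, up to an error bounded by the inverse square root of the distance to that geodesic.
We apply this to auxiliary geodesics placed slightly below $\gamma$.
The extension rests on weighted estimates for Cauchy data near the glancing set.
Estimates of this kind for interior hypersurfaces were proved by Christianson-Hassell-Toth \cite{CHT} and Galkowski \cite{G}.
Reflection across the boundary and flux estimates are used as in \cite{S,SS,B}.

For Theorem \ref{th3} we trap a solution of the Schr\"odinger equation on a half-line by moving the endpoint.
Control by moving walls has been studied for bounded domains; see \cite{DJT} and its references.
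Our basic step uses a wall moving like $|t|^{1/2}$.
It is a time-reversed version of the mirror that Schmidt-Muga-Ruschhaupt \cite{SMR} use to stop particles.

\section{Reductions}

In this section we reduce Theorems \ref{th1} and \ref{th2} to estimates for a function which travels almost parallel to the boundary, and we bound that function on certain pieces of $\gamma$.
By Sobolev embedding we may assume $\la$ is large.

Fix an even $\beta\in C_0^\infty(-2,2)$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$.
The spectrum of a function is the support of its Fourier transform in the indicated variable.
We write $O_2(\la)$ for a function with $L^2$ norm $O(\la)$.
We will often use that the commutator of a Lipschitz function with $\mu(D/\la)$, where $\mu\in C_0^\infty$, has norm $O(\la^{-1})$ on $L^2$.

For an open set $U\subset\R^2$ and the Helmholtz operator $P$ under discussion, let
\[
\|u\|_{H^2_\la(U)}=\sum_{|\alpha|\le2}\la^{-|\alpha|}\|\del^\alpha u\|_{L^2(U)},
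\qquad
\|u\|_{X(U)}=\|u\|_{H^2_\la(U)}+\la^{-1}\|Pu\|_{L^2(U)}.
\]
We get an equivalent norm if we change coordinates, add first order terms to $P$, or multiply $P$ by a function comparable to one.
Multiplication by a fixed smooth cutoff is bounded on $X(U)$.

We need two propositions about operators on $\R^2$ of the form
\[
P=\del_t^2+Q(t),\qquad Q(t)=\del_s\,a(s,t)\,\del_s+\la^2b(s,t),
\]
where $a$ and $b$ are real, smooth, and bounded together with their gradients.
Both will be proved in Section 5.
Hats denote the Fourier transform in $s$, with dual variable $\xi$.
The Cauchy data of $u$ are $(f_0,f_1)=(u,\del_tu)|_{t=0}$.

\begin{Proposition}\label{cauchy}
Let $0<c_1<c_2\le1$.
Assume $\langle Q(t)f,f\rangle\approx\la^2\|f\|_2^2$ for $|t|\le1$ whenever $f$ has spectrum in $|\xi|\le c_2\la$.

\textup{(a)} If $u$ has spectrum in $|\xi|\le c_1\la$, then $\|f_0\|_2+\la^{-1}\|f_1\|_2\lesssim\|u\|_{X(t>0)}$.

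\textup{(b)} Any pair $(f_0,f_1)$ in $L^2$ with spectrum in $|\xi|\le c_1\la$ is the Cauchy data of a function $v$ with spectrum in $|\xi|\le c_2\la$ and $\|v\|_{X(\R^2)}\lesssim\|f_0\|_2+\la^{-1}\|f_1\|_2$.
The function $v$ depends continuously on the data and the coefficients.
\end{Proposition}

The second proposition treats all frequencies, in the case where $t=0$ is a geodesic.
Define
\[
\nu(\xi)=|\xi^2-\la^2|^{1/2},\qquad k=\nu+\la^{1/2},\qquad B_K=\beta\big((D_s^2-\la^2)/K^2\big).
\]
If $\Theta$ ranges over a bounded subset of $C_0^\infty(\R)$, then the convolution kernel of $\Theta((D_s^2-\la^2)/K^2)$ is bounded by
\begin{equation}\label{kernel}
C\rho(1+\rho|s|)^{-3},\qquad\rho=\min(K^2/\la,K),
\end{equation}
because its symbol is a sum of at most two bumps of width $\rho$.
In particular $B_K$ is uniformly bounded on $L^p$.
Also
\begin{equation}\label{sob}
\|f\|_{L^p(\R)}\lesssim\la^{-1/p}\Big(\int k|\hat f|^2\,d\xi\Big)^{1/2},\qquad4\le p<\infty.
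\end{equation}
Indeed $k\gtrsim\la^{2/p}|\xi\mp\la|^{1-2/p}$ for $\pm\xi>0$, and $\dot H^{1/2-1/p}(\R)\subset L^p(\R)$.

\begin{Proposition}\label{half}
Assume
\begin{equation}\label{fermi}
b=1,\qquad|a-1|+|\del_sa|\lesssim t^2,\qquad|\del_ta|\lesssim|t|.
\end{equation}
Let $u$ satisfy $\|u\|_{X(t>0)}+\sup_s\|u(s,\cdot)\|_{L^2(0,\infty)}\le1$.

\textup{(a)} We have $\int_{|\xi|\le\la}k|\hat f_0|^2d\xi\lesssim\la$, and $\|B_Kf_0\|_\infty\lesssim K^{1/2}$ for $K\ge\la^{1/2}$.

\textup{(b)} For $t>0$ we can write $u=v+h$, where $\|v\|_{X(\R^2)}\lesssim1$ and $|h(s,t)|\lesssim t^{-1/2}$.

\textup{(c)} Every $v\in X(\R^2)$ satisfies $\|v(\cdot,0)\|_{L^p}\lesssim\la^{1/2-1/p}\|v\|_{X(\R^2)}$ for $4\le p\le\infty$.
\end{Proposition}

In Fermi coordinates about a geodesic, $\Delta_g+\la^2$ satisfies \eqref{fermi} up to first order terms.
To apply Proposition \ref{half} we multiply the function by a cutoff and $a-1$ by a larger cutoff.
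Part (c) then gives the estimate of \cite{BGT} in the form
\begin{equation}\label{bgt}
\|v\|_{L^p(\gamma)}\lesssim\la^{\sigma(p)}\|v\|_{X(U)},
\end{equation}
where $U$ is a neighborhood of $\gamma$ of fixed width in a surface without boundary.

Now let $\|u\|_\la=1$.
By elliptic regularity, $\|u\|_{H^j(M)}\lesssim\la^j$ for $j\le2$.
We use a partition of unity whose members have vanishing normal derivative on $\del M$, and we cut $\gamma$ into boundedly many short pieces.
Interior charts are handled by \eqref{bgt}.
In boundary normal coordinates, $M$ is given by $y\ge0$ and
\[
g=G(x,y)\,dx^2+dy^2,\qquad G(x,0)=1,\qquad\kappa(x)=-\tfrac12\del_yG(x,0).
\]
Let $c_0$ be a small absolute constant and let $\delta\ll c_0^2$.
After dilating the metric and extending $G$ to $\R^2$, we may assume that $\|G-1\|_{C^{10}}\le\delta$, that all derivatives of $G$ are bounded, and that $\gamma$ and the support of $u$ lie in the unit disc.
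Fermi coordinates about any geodesic meeting the disc of radius $2$ are then close to a rigid motion on the disc of radius $5$.
Let $\chi$ be a cutoff supported in the disc of radius $4$ and equal to one on the disc of radius $3$.
Put $\tilde G(x,y)=G(x,|y|)$ and
\[
P=G^{-1}\del_x^2+\del_y^2+\la^2,\qquad\tilde P=\tilde G^{-1}\del_x^2+\del_y^2+\la^2.
\]
Let $X$ and $\tilde X$ be the corresponding spaces on $\R^2$, and let $(\xi,\eta)$ be dual to $(x,y)$.

\begin{Lemma}\label{split}
For $y>0$ we have $u=v+w$, where $\|v\|_X+\|w\|_{\tilde X}\lesssim1$ and $w$ has spectrum in $|\eta|\le c_0\la$.
\end{Lemma}

\begin{proof}
Let $u_0=\mu(D_x/\la)u$, where $\mu(\xi)=1$ for $\xi^2\le1-c_0^2/8$ and $\mu(\xi)=0$ for $\xi^2\ge1-c_0^2/16$.
Then $\|u_0\|_{X(y>0)}\lesssim1$.
By Proposition \ref{cauchy} there is a bounded element of $X$ with the same Cauchy data on $y=0$.
Using it for $y<0$, we extend $u_0$ to a bounded element of $X$.

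The function $u-u_0$ satisfies the boundary condition.
Let $U$ be its odd extension in the Dirichlet case and its even extension in the Neumann case, and let $w=\beta(2D_y/(c_0\la))U$.
Both $U$ and $w$ are bounded in $\tilde X$.
The spectrum of $U-w$ lies in $\xi^2+\eta^2\ge(1+c_0^2/8)\la^2$, so
\[
\|U-w\|_{H^2_\la}\le Cc_0^{-2}\big(\la^{-2}\|\tilde P(U-w)\|_2+\delta\|U-w\|_{H^2_\la}\big).
\]
Hence $\|U-w\|_{H^2_\la}\lesssim\la^{-1}$, which gives $\|U-w\|_X\lesssim1$.
Take $v=u_0+U-w$.
\end{proof}

By \eqref{bgt}, it remains to estimate $w$.
Call a curve steep if it is part of a graph $x=\zeta(y)$ with $|\zeta'|\le10$.

\begin{Lemma}\label{flux}
Let $z$ be bounded in $X$ or in $\tilde X$, with spectrum in $|\eta|\le4c_0\la$.
Then $z$ and $\la^{-1}\del_xz$ are bounded in $L^2$ of every steep curve.
\end{Lemma}

\begin{proof}
Let $a$ be $G^{-1}$ or $\tilde G^{-1}$, as appropriate.
We have
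\[
2\operatorname{Re}\big[(az_{xx}+z_{yy}+\la^2z)\bar z_x\big]=\del_x\big(a|z_x|^2+\la^2|z|^2-|z_y|^2\big)+2\del_y\operatorname{Re}(z_y\bar z_x)-a_x|z_x|^2.
\]
Integrate over $x<\zeta(y)$.
With norms in $L^2(dy)$ along the graph, this gives
\[
\|z_x\|_\zeta+\la\|z\|_\zeta\le O(\la)+C\|z_y\|_\zeta,
\]
where $C$ is absolute.
Now $z_y$ is the convolution of $z$ in $y$ with a kernel of $L^1$ norm $O(c_0\la)$, and translates of steep graphs are steep.
So $\|z_y\|_\zeta\le Cc_0\la\sup_\zeta\|z\|_\zeta$.
The supremum is finite because $z\in H^1$, and it can be absorbed because $c_0$ is small.
\end{proof}

Applying this on vertical lines and using Bernstein's inequality, we get $\|w\|_\infty\lesssim\la^{1/2}$.
This settles the case $p=\infty$.
If $\gamma$ is steep, then $\|w\|_{L^2(\gamma)}\lesssim1$ and \eqref{main} follows for all $p$.
So we may assume that $\gamma$ is a graph
\[
y=\psi(x),\qquad x\in I\subset[-1,1],\qquad\psi\ge0,\quad|\psi'|\le\tfrac18.
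\]
The geodesic equation for a graph is
\begin{equation}\label{geo}
\psi''=\tfrac12G_y+\frac{G_x}{2G}\psi'+\frac{G_y}{G}\psi'^2.
\end{equation}

For a closed interval $J\subset I$, let $\gamma_J$ be the part of $\gamma$ over $J$.
Call $J$ \emph{good} if there is a function $d(x)=\alpha+\omega|x-x_*|$, where $x_*$ is an endpoint of $J$, $0<\alpha\lesssim1$ and $0\le\omega\lesssim1$, such that
\begin{equation}\label{good}
\int_J\Big(\la^{-1}d^{-2}+\la|\kappa|(d-\psi)_++\la(d-\psi)_+^3\Big)dx\lesssim1.
\end{equation}
The constants here are always independent of $\la$, $\gamma$ and $J$.

\begin{Lemma}\label{Lgood}
If $J$ is good, then $\|w\|_{L^4(\gamma_J)}\lesssim\la^{1/4}$.
\end{Lemma}

\begin{proof}
Multiplying $d$ by a small constant, we may assume $\alpha,\omega\le1/100$.
Let $\ell$ be the geodesic $y=\phi(x)$ of the extended metric for which $\psi-\phi$ agrees with $d/2$ to first order at $x_*$, from within $J$.
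By \eqref{geo}, the difference $D=\psi-\phi$ satisfies $|D''|\lesssim\delta(|D|+|D'|)$.
So $d/4\le\psi-\phi\le d$ on $J$.
We will modify $w$ so that $Pw=O_2(\la)$ above $\ell$.

Apply Proposition \ref{cauchy}(b) to $GP$, with $s=y$, $t=x-x'$, $c_1=2c_0$ and $c_2=4c_0$.
It gives a function $V_{x'}(f_0,f_1)$ with prescribed Cauchy data on the line $x=x'$.
If $J=[x_0,x_1]$, define
\begin{equation}\label{glue}
W_J=\begin{cases}V_{x_0}\big((w,w_x)|_{x=x_0}\big)&\text{if }x<x_0,\\ w&\text{if }x\in J,\\ V_{x_1}\big((w,w_x)|_{x=x_1}\big)&\text{if }x>x_1.\end{cases}
\end{equation}
By Lemma \ref{flux} the outer two functions are bounded in $X$.
So $W_J$ is bounded in $H^2_\la$, and
\[
GPW_J=1_J(x)(G-\tilde G)(\del_y^2+\la^2)w+O_2(\la).
\]

For $x\in J$ let $\Gamma(x,y)=(G-\tilde G)\big(x,\max(y,\phi(x))\big)$, and let $\Gamma=0$ for $x\notin J$.
This function is Lipschitz in $y$.
The difference $G-\tilde G$ vanishes for $y\ge0$ and equals $-4\kappa y+O(|y|^3)$ for $y<0$.
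Since $-\phi\le d-\psi$, we get $|\Gamma|\lesssim|\kappa|(d-\psi)_++(d-\psi)_+^3$.
Put
\[
R=\beta\big(D_y/(c_0\la)\big)\big[\Gamma(\del_y^2+\la^2)w\big].
\]
Commuting $\Gamma$ with the multiplier shows that $GPW_J=R+O_2(\la)$ above $\ell$.
We have $\|R\|_2\lesssim\la^2$, and by Lemma \ref{flux} and \eqref{good},
\begin{equation}\label{L1}
\int_J\|R(x,\cdot)\|_{L^2(\R)}\,dx\lesssim\la.
\end{equation}
Define
\[
Z=\int_J1_{\{x>x'\}}V_{x'}\big(0,R(x',\cdot)\big)\,dx'.
\]
Then $\|Z\|_{H^2_\la}\lesssim1$ and $GPZ=R+O_2(\la)$.
Minkowski's inequality, \eqref{L1} and \eqref{bgt} give $\|Z\|_{L^4(\gamma)}\lesssim\la^{1/4}$.
In the same way, Lemma \ref{flux} shows that $Z$ and $W_J$ are bounded in $L^2$ of every steep curve.

Take Fermi coordinates $(s,t)$ about $\ell$, with $t>0$ above $\ell$.
The curves on which $s$ is constant are steep, so Proposition \ref{half}(b) applies to $\chi(W_J-Z)$.
On $\gamma_J$ we obtain $w=Z+v+h$ and $t\approx d$.
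We bound $v$ by \eqref{bgt}, and $\|h\|_{L^4(\gamma_J)}^4\lesssim\int_Jd^{-2}dx\lesssim\la$.
\end{proof}

\section{End of Proof of Theorem \ref{th2}}

We have to cover $I$ by few good intervals.
First we simplify \eqref{geo}.
By Taylor's formula it can be written as
\[
\psi''-A(x)\psi-B(x)\psi'=-\kappa(x),
\]
where $A,B=O(\delta)$, and each derivative of $A$ and $B$ is bounded uniformly in $\gamma$.
Let $j_1$ and $j_2$ solve the homogeneous equation with data $(1,0)$ and $(0,1)$ at an endpoint of $I$.
Use $\tau=j_2/j_1$ as a new variable and write $\psi=j_1\Psi(\tau)$.
Then $j_1\approx1$, $d\tau/dx\approx1$, each derivative of $\Psi$ is uniformly bounded, and
\begin{equation}\label{Psi}
j_1(d\tau/dx)^2\,\Psi''(\tau)=-\kappa.
\end{equation}
Say that an interval is good for $\Psi$ if \eqref{good} holds with $(\tau,\Psi,\Psi'')$ in place of $(x,\psi,\kappa)$.
The corresponding interval in $x$ is then good, as we see after multiplying $d$ by a small constant.

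\begin{Lemma}\label{cover}
Let $\Psi\ge0$ be bounded in $C^2$ on an interval of bounded length.

\textup{(a)} If $\Psi''\ge0$, the interval is a union of at most four intervals which are good for $\Psi$.

\textup{(b)} If $\Psi''\le0$, it is a union of $O(\log\la)$ such intervals $J$, with $\sum|J|^q\le C_q$ for each $q>0$.

\textup{(c)} If $\Psi''\le0$, and $\int_J|\Psi''|\lesssim\int_{J'}|\Psi''|$ whenever $J'$ is one half of a subinterval $J$, then four intervals suffice.
\end{Lemma}

\begin{proof}
After cutting at an extremum and reflecting, we may assume $\Psi$ is nondecreasing on $[0,T]$.
The constant function $d=(|J|/\la)^{1/2}$ shows that $J$ is good if
\begin{equation}\label{flat}
\la|J|\Big(\int_J|\Psi''|\Big)^2\lesssim1.
\end{equation}

(a) The function $\la\Psi\Psi'$ is nondecreasing.
Choose $\tau_1\in[0,T]$ so that it is at most $1$ to the left of $\tau_1$ and at least $1$ to the right.
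If $\tau_1<T$, let $d$ on $[\tau_1,T]$ be the tangent line to $\Psi$ at $\tau_1$.
Then $d\le\Psi$ and $\int d^{-2}\le(\Psi\Psi')(\tau_1)^{-1}\le\la$.

If $\tau_1>0$, put
\[
m_0=\int_0^{\tau_1}\Psi''d\tau\le\Psi'(\tau_1),\qquad m_1=\int_0^{\tau_1}(\tau_1-\tau)\Psi''d\tau\le\Psi(\tau_1).
\]
Then $\la m_0m_1\le1$.
Since $0\le\Psi''\lesssim1$, we have $m_0^2\lesssim m_1\lesssim m_0$, and so $m_1\lesssim m_0\lesssim\la^{-1/3}$.
On $[0,\tau_1]$ take
\[
d=\alpha+\frac{\tau_1-\tau}{\la\alpha},\qquad\alpha=m_1+\la^{-2/3}.
\]
Then $\int d^{-2}\le\la$, $d\lesssim\la^{-1/3}$, and $\la\int\Psi''d=\la\alpha m_0+m_1/\alpha\lesssim1$.
So this interval is good too.

(b) The interval $[0,\la^{-1/3}]\cap[0,T]$ satisfies \eqref{flat}.
Cover the rest by intervals $J=[L,2L]\cap[0,T]$ with $L=2^j\la^{-1/3}$.
If $\Psi(L)\ge(L/\la)^{1/2}$, then $d=(L/\la)^{1/2}$ shows that $J$ is good.
Otherwise concavity gives $\int_J|\Psi''|\le\Psi'(L)\le\Psi(L)/L\le(\la L)^{-1/2}$, and \eqref{flat} holds.

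(c) Let $m=\Psi'(0)$.
By hypothesis,
\[
m=\Psi'(T)+\int_0^T|\Psi''|\lesssim\Psi'(T)+\int_{T/2}^T|\Psi''|=\Psi'(T/2).
\]
Hence $\Psi(\tau)\ge cm\tau$ on $[0,T]$.
Let $\tau_1=\min(T,1/(\la m^2))$.
Then $[0,\tau_1]$ satisfies \eqref{flat}, and $d=cm\tau$ shows that $[\tau_1,T]$ is good.
\end{proof}

Under the hypothesis of Theorem \ref{th2}(a), compactness lets us cover $\del M$ by finitely many closed arcs, on each of which either $\kappa\le0$ or $\kappa\approx|x-x_0|^j$ for some $x_0$ and some integer $j\ge0$.
By \eqref{Psi}, Lemma \ref{cover}(a) applies over arcs of the first kind, and Lemma \ref{cover}(c) applies over arcs of the second kind.
So $I$ is a union of boundedly many good intervals, and Lemma \ref{Lgood} gives \eqref{main} for $p=4$.
The other exponents follow from H\"older's inequality and the case $p=\infty$.

Under the hypothesis of Theorem \ref{th2}(b), we use Lemma \ref{cover}(a) and (b).
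For $p\le4$, H\"older's inequality and Lemma \ref{Lgood} give
\[
\|w\|_{L^p(\gamma)}^p\lesssim\la^{p/4}\sum|J|^{1-p/4}.
\]
The sum is $O(1)$ if $p<4$ and $O(\log\la)$ if $p=4$.
The case $p>4$ is part of Theorem \ref{th1}, which we prove next.

\section{End of Proof of Theorem \ref{th1}}

Fix $\eps>0$, and cut the domain of $\Psi$ into $O(\la^\eps)$ intervals of length at most $\la^{-\eps}$.
On each of them, a Taylor polynomial of degree depending only on $\eps$ approximates $\Psi$ in $C^2$ to within $\la^{-2}$, once $\la$ is large.
Adding $\la^{-2}$ gives a nonnegative polynomial $\Psi_1$.
Its second derivative changes sign boundedly often, so by Lemma \ref{cover} the interval is a union of $O(\log\la)$ intervals which are good for $\Psi_1$.
These are good for $\Psi$, because the integral in \eqref{good} changes by $O(\la^{-1})$.
Lemma \ref{Lgood} now gives
\begin{equation}\label{epsloss}
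\|w\|_{L^4(\gamma)}\le C_\eps\la^{1/4+\eps}.
\end{equation}
This proves the theorem for $p\le4$.

Let $4<p<\infty$.
Define $W_I$ by \eqref{glue}, take Fermi coordinates $(s,t)$ about the extension of $\gamma$, and let $f=(\chi W_I)(\cdot,0)$.
By \eqref{epsloss} over $I$ and Proposition \ref{half}(c) elsewhere, $\|f\|_4\le C_\eps\la^{1/4+\eps}$.
Since $\psi\ge0$ on $I$, we have $PW_I=O_2(\la)$ for $t>0$.
So Proposition \ref{half}(a) applies to $\chi W_I$.
With $K=\la^{3/4}$ we get
\[
\|B_Kf\|_p\le\|B_Kf\|_4^{4/p}\|B_Kf\|_\infty^{1-4/p}\lesssim\la^{\frac38-\frac1{2p}+\frac{4\eps}p}\le\la^{\frac12-\frac1p}
\]
if $\eps$ is small.
By \eqref{sob}, it remains to show that $\int_{\nu\ge K}k|\hat f|^2d\xi\lesssim\la$.
Proposition \ref{half}(a) gives this for the part where $|\xi|\le\la$.

For the other part, let $P_0=\del_s^2+\del_t^2+\la^2$.
When $x\in I$ and $y<0$, we have $|G-\tilde G|\lesssim|y|\le\psi(x)-y\lesssim|t|$ on the support of $\chi$.
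With \eqref{fermi}, this shows that on the whole plane
\[
P_0(\chi W_I)=(1+\la|t|)F,\qquad\|F\|_2\lesssim\la.
\]
For $|\xi|>\la$ we can solve this equation in $t$ and obtain
\[
\hat f(\xi)=-\frac1{2\nu}\int e^{-\nu|t|}(1+\la|t|)\hat F(\xi,t)\,dt.
\]
If also $\nu\ge K$, the Cauchy-Schwarz inequality gives
\[
k|\hat f(\xi)|^2\lesssim\nu^{-2}(1+\la/\nu)^2\int|\hat F(\xi,t)|^2dt\lesssim\la^{-1}\int|\hat F(\xi,t)|^2dt.
\]
Integrating in $\xi$ finishes the proof of Theorem \ref{th1}.

\section{Proof of Propositions \ref{cauchy} and \ref{half}}

We start with an energy estimate for waves that cross $t=0$ at an angle comparable to $\theta$.

\begin{Lemma}\label{band}
Let $\la^{-1/2}\le\theta\le1$ and $r\approx\theta$.
Let $\Pi=1_S(D_s)$, where $S\subset[-\la,\la]$.
Assume that for $|t|\le r$,
\[
|\del_ta|+|\del_tb|\lesssim\theta,\qquad\langle Q(t)f,f\rangle\approx(\la\theta)^2\|f\|_2^2\quad\text{if }f=\Pi f.
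\]
For $z=\Pi z$, put $N(t)=\|z(t)\|_2+(\la\theta)^{-1}\|\del_tz(t)\|_2$.
Then for $|t_1|,|t_2|\le r$,
\begin{gather}
N(t_1)\lesssim N(t_2)+(\la\theta)^{-1}\Big|\int_{t_2}^{t_1}\|\Pi Pz(t)\|_2\,dt\Big|,\label{en1}\\
\theta^{1/2}N(0)\lesssim\|z\|_{L^2(0<t<r)}+\la^{-1}\|Pz\|_{L^2(0<t<r)}.\label{en2}
\end{gather}
\end{Lemma}

\begin{proof}
The energy $E=\|\del_tz\|_2^2+\langle Qz,z\rangle$ is comparable to $(\la\theta N)^2$.
Its derivative is $2\operatorname{Re}\langle\Pi Pz,\del_tz\rangle+\langle Q'z,z\rangle$, and the last term is $O(\theta\la^2\|z\|_2^2)=O(E/\theta)$.
Gr\"onwall's inequality gives \eqref{en1}.

Take $t_1=0$ and average over $0<t_2<r$.
With norms over $0<t<r$, this gives \eqref{en2} with the extra term $(\la\theta)^{-1}\|\del_tz\|$.
Since $r\gtrsim(\la\theta)^{-1}$,
\[
(\la\theta)^{-1}\|\del_tz\|\lesssim\|z\|+(\la\theta)^{-2}\|\del_t^2z\|\lesssim\|z\|+\la^{-1}\|Pz\|.
\]
In the last step we used $\del_t^2z=\Pi Pz-\Pi Q\Pi z$ and $\la\theta^2\ge1$.
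\end{proof}

Let $\mu(D_s)$ be a multiplier with bounded symbol supported in $S$, whose kernel has first absolute moment $O((\la\theta^2)^{-1})$.
From $[Q,\mu]=[a,\mu]\del_s^2+[\del_sa,\mu]\del_s+\la^2[b,\mu]$ we get
\begin{equation}\label{comm}
\|[Q(t),\mu]f\|_2\lesssim\la\theta^{-2}\sup_s\big(|\del_sa|+|\del_sb|\big)\sum_{j\le2}\la^{-j}\|\del_s^jf\|_2.
\end{equation}
Suppose $\mu=1$ on the spectrum of a pair $(f_0,f_1)$.
Let $z=\Pi z$ solve the ordinary differential equation $\del_t^2z+\Pi Q\Pi z=0$ with these data.
By \eqref{en1}, $N(t)\lesssim N(0)$ for $|t|\le r$.
The function $v=\beta(2t/r)\mu z$ has the same Cauchy data, and
\begin{equation}\label{lift}
Pv=\beta(2t/r)[Q,\mu]z+e,\qquad\|v\|_{H^2_\la}+\la^{-1}\|e\|_2\lesssim\theta^{1/2}N(0).
\end{equation}
Here $e=[\del_t^2,\beta(2t/r)]\mu z$, and both $v$ and $e$ have spectrum in $S$.

Proposition \ref{cauchy} follows from \eqref{en2}, \eqref{comm} and \eqref{lift} with $\theta=r=1$ and $S=[-c_2\la,c_2\la]$.

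For the rest of this section assume \eqref{fermi}.
With $P_0=\del_s^2+\del_t^2+\la^2$, we have
\begin{equation}\label{P0}
P_0u=(1+\la t^2)F,\qquad\|F\|_{L^2(t>0)}\lesssim\la\|u\|_{X(t>0)}.
\end{equation}
We measure Cauchy data $f=(f_0,f_1)$ by
\[
|f|_1^2=\la^{-1}\int_{|\xi|\le\la+1}\big(k|\hat f_0|^2+k^{-1}|\hat f_1|^2\big)d\xi,\qquad
|f|_2^2=\la^{-2}\int_{|\xi|>\la+1}\big(k^3|\hat f_0|^2+k|\hat f_1|^2\big)d\xi.
\]

For dyadic $\theta\in[\la^{-1/2},1]$, let $Z_\theta=\{\theta^2/4<1-\xi^2/\la^2\le\theta^2\}$.
On $Z_\theta$ we have $k\approx\la\theta$, and on the rest of $\{|\xi|\le\la+1\}$ we have $k\approx\la^{1/2}$.
Let $\mu_\theta(\xi)=\mu((1-\xi^2/\la^2)/\theta^2)$, where $\mu\in C_0^\infty(\frac18,2)$ equals one on $[\frac14,1]$.
By \eqref{fermi}, Lemma \ref{band} applies with $S=\operatorname{supp}\mu_\theta$ and $r=c\theta$, for a small fixed $c$.
By \eqref{kernel}, so does \eqref{comm}, and the factor in front of its sum is $O(\la t^2/\theta^2)$.

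\begin{Lemma}\label{trace}
If $\|u\|_{X(t>0)}\le1$, then its Cauchy data satisfy
\[
\int\big(k^{-1}|\hat f_0|^2+k^{-3}|\hat f_1|^2\big)d\xi\lesssim1,\qquad|f|_1\lesssim1,\qquad\int_{|\xi|>\la+1}k|\hat f_1+\nu\hat f_0|^2d\xi\lesssim\la^2.
\]
\end{Lemma}

\begin{proof}
For functions of one variable and $K>0$,
\begin{equation}\label{oneD}
|q(0)|^2+K^{-2}|q'(0)|^2\lesssim K\int_0^{1/K}\big(|q|^2+K^{-4}|q''|^2\big)dt.
\end{equation}
Apply this to $\hat u(\xi,\cdot)$ with $K=k$.
For $0<t<1/k$, \eqref{P0} gives $|\del_t^2\hat u|\lesssim k^2|\hat u|+|\hat F|$.
Since $k^4\ge\la^2$, the first estimate follows.

The first estimate controls the part of $|f|_1$ where $k\approx\la^{1/2}$.
For the rest, apply \eqref{en2} to $z=\mu_\theta u$ and sum the squares.
The functions $\mu_\theta u$ are almost orthogonal, and so are the functions $\mu_\theta Pu$.
The commutators contribute at most a constant times
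\[
\int_0^\infty\sum_{\theta\ge t}(t/\theta)^4\sum_{j\le2}\la^{-2j}\|\del_s^ju(t)\|_2^2\,dt\lesssim1.
\]
This proves the second estimate.

For $|\xi|>\la+1$, integration by parts gives
\[
\hat f_1+\nu\hat f_0=-\int_0^\infty e^{-\nu t}(1+\la t^2)\hat F(\xi,t)\,dt.
\]
Since $\nu^2\ge\la$, the third estimate follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{Lemma}\label{Llift}
Any pair $f$ with $|f|_1+|f|_2\le1$ is the Cauchy data of a function $v$ with $\|v\|_{X(\R^2)}\lesssim1$.
\end{Lemma}

\begin{proof}
Apply \eqref{lift} to $1_{Z_\theta}(D_s)f$, and let $N_\theta$ be the corresponding value of $N(0)$.
Then $\sum\theta N_\theta^2\lesssim1$.
The resulting functions $v_\theta$ and errors $e_\theta$ can be summed by almost orthogonality.
For fixed $t$, the sum of the commutator terms has $L^2$ norm at most
\[
C\la\sum_{\theta\ge|t|}(t/\theta)^2N_\theta\lesssim\la\Big(\sum_{\theta\ge|t|}N_\theta^2\Big)^{1/2}.
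\]
The integral of the square over $t$ is $O(\la^2\sum\theta N_\theta^2)$.
So $\sum v_\theta$ is bounded in $X(\R^2)$.

At the remaining frequencies, put $\hat v=(\hat f_0+t\hat f_1)\beta(kt)$.
For $j\le2$,
\[
\int|\del_t^j\hat v|^2dt\lesssim k^{2j-4}\big(k^3|\hat f_0|^2+k|\hat f_1|^2\big).
\]
The integral of the last factor over these frequencies is $O(\la^2)$.
Hence $P_0v=O_2(\la)$.
Since $|\xi|\le\la+k$ and $k^2\ge\la$, we also have $\|v\|_{H^2_\la}\lesssim1$.
Finally $t^2\lesssim\la^{-1}$ on the support of $v$, so $(P-P_0)v=O_2(\la)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
(a) The first assertion is contained in Lemma \ref{trace}.
For the second, write
\[
\del_t^2B_Ku=(D_s^2-\la^2)B_Ku+(1+\la t^2)B_KF.
\]
By \eqref{kernel}, the kernels of $B_K$ and $K^{-2}(D_s^2-\la^2)B_K$ are bounded in $L^1$, and the kernel of $B_K$ has $L^2$ norm $O(K\la^{-1/2})$.
So for each $s$, the norms of $B_Ku$ and $\del_t^2B_Ku$ in $L^2(0<t<1/K)$ are $O(1)$ and $O(K^2+K\la^{1/2})=O(K^2)$.
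Now use \eqref{oneD}.

(b) Define
\[
\hat h(\xi,t)=m(\xi)e^{-\nu t}\hat f_0(\xi),\qquad m=1_{\{|\xi|>\la\}}\big(1-\beta(\nu^2/\la)\big).
\]
Then $P_0h=0$.
We have $\nu\approx k$ on the support of $m$, and $m=1$ for $|\xi|>\la+1$.
For $|\alpha|\le2$,
\[
\|(1+\la t^2)\del^\alpha h\|_{L^2(t>0)}^2\lesssim\int(\la+|\xi|)^{2|\alpha|}k^{-1}|\hat f_0|^2d\xi\lesssim\la^{2|\alpha|}.
\]
Here we used Lemma \ref{trace} for $|\xi|\le2\la$, and the trace theorem for $H^2$ for $|\xi|>2\la$.
By \eqref{fermi}, $\|h\|_{X(t>0)}\lesssim1$.

Let $f'$ be the Cauchy data of $u-h$.
Then $|f'|_1\lesssim|f|_1$, and for $|\xi|>\la+1$ the Fourier transform of $f'$ is $(0,\hat f_1+\nu\hat f_0)$.
So $|f'|_1+|f'|_2\lesssim1$ by Lemma \ref{trace}.
Let $v=u-h$ for $t>0$, and use Lemma \ref{Llift} to continue $v$ to $t<0$.

To bound $h$ pointwise, write $m$ as the sum of $1_{\{|\xi|>\la\}}(\beta(\nu^2/K^2)-\beta(4\nu^2/K^2))$ over $K=2^j\la^{1/2}$ with $j\ge1$.
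By \eqref{kernel}, each term times $e^{-\nu t}$ has a kernel of $L^1$ norm $O((1+Kt)^{-1})$.
The symbol of $B_{2K}$ equals one on its support.
So (a) gives
\[
|h(s,t)|\lesssim\sum_KK^{1/2}(1+Kt)^{-1}\lesssim t^{-1/2}.
\]

(c) Let $\|v\|_{X(\R^2)}=1$.
Lemma \ref{trace}, applied on both sides of $t=0$, controls both $\hat f_1+\nu\hat f_0$ and $\hat f_1-\nu\hat f_0$.
Thus
\[
\int_{|\xi|\le\la+1}k|\hat f_0|^2d\xi\lesssim\la,\qquad\int_{|\xi|>\la+1}k^3|\hat f_0|^2d\xi\lesssim\la^2.
\]
For $p<\infty$ we conclude by \eqref{sob}.
For $p=\infty$ we use the Cauchy-Schwarz inequality, with $\int_{|\xi|\le\la+1}k^{-1}\lesssim1$ and $\int_{|\xi|>\la+1}k^{-3}\lesssim\la^{-3/2}$.
\end{proof}

\section{Proof of Theorem \ref{th3}}

Let $L=i\del_t+\frac12\del_y^2$.
A \emph{wall} is a smooth function $\phi<0$ on a compact time interval.
A function $u$ is \emph{admissible} if it is smooth and compactly supported on $\{y\ge\phi(t)\}$, and on the wall it satisfies
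\[
u=0\quad\text{(Dirichlet case)},\qquad\del_yu=i\phi'u\quad\text{(Neumann case)}.
\]
We extend $u$ and $Lu$ by zero to $y<\phi(t)$.
The theorem will be deduced from the following lemma.

\begin{Lemma}\label{model}
For every compact interval $K$ and every $n$, there are a wall on $K$ and an admissible $u$, vanishing for $t$ near the ends of $K$, such that
\[
\|u\|_{L^2(K\times\R)}+\|Lu\|_{L^2(K\times\R)}\le1,\qquad\|u(\cdot,0)\|_{L^2(K)}\ge n.
\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{th3}]
Take $\phi_n$ and $u_n$ from the lemma with $K=[2^{-n},\frac32 2^{-n}]$, and extend $\phi_n$ to a smooth negative function on $\R$.
Let $\chi_n(x)=\chi(2^nx)$, where $\chi\in C_0^\infty(0.9,1.6)$ takes values in $[0,1]$ and equals one on $[1,\frac32]$.
Set $Y(x)=0$ for $x\le0$, and
\[
Y(x)=\sum_{n\ge1}\la_n^{-1/2}\chi_n(x)\phi_n(x)-\Big(1-\sum_{n\ge1}\chi_n(x)\Big)e^{-1/x}\qquad\text{for }x>0.
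\]
If $\la_n$ grows fast enough, $Y$ is smooth and $-1<Y<0$ for $x>0$.
Let $M$ be a smooth bounded domain which agrees with $\{y\ge Y(x)\}$ in $[-2,2]^2$, and let $\gamma=[0,1]\times\{0\}$.

Dropping the index $n$, put $U(x,y)=\la^{1/4}e^{i\la x}u(x,\la^{1/2}y)$.
Then
\[
(\Delta+\la^2)U=\la^{1/4}e^{i\la x}(2\la Lu+\del_t^2u)(x,\la^{1/2}y).
\]
In the Dirichlet case $U$ satisfies the boundary condition.
The Neumann condition for $U$ reads $u_y-i\phi'u=\la^{-1}\phi'u_t$ on the wall.
We achieve it by adding to $u$ the function
\[
\frac{\phi'(t)\,u_t(t,\phi(t))}{\la+\phi'(t)^2}\,\big(y-\phi(t)\big)\beta\big(y-\phi(t)\big),
\]
which tends to zero in $C_0^\infty$ as $\la\to\infty$.
So if $\la_n$ is large enough,
\[
\|U_n\|_{\la_n}\le3,\qquad\|U_n\|_{L^2(\gamma)}\ge\tfrac n2\la_n^{1/4}.
\]

Let $\Pi_j$ project onto frequencies in $[j,j+1)$.
If the theorem failed for this $M$ and $\gamma$, we would have $\|\Pi_jU\|_{L^2(\gamma)}\lesssim(1+j)^{1/4}\|\Pi_jU\|_{L^2(M)}$ for all $j$ and $U$.
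This would give
\[
\|U\|_{L^2(\gamma)}\lesssim\Big(\sum_j\frac{(1+j)^{1/2}}{(1+|j-\la|)^2}\Big)^{1/2}\|U\|_\la\lesssim\la^{1/4}\|U\|_\la,
\]
which the functions $U_n$ contradict.
\end{proof}

To prove Lemma \ref{model} we work with approximate solutions.
A \emph{path} on $[t_0,t_1]$ is a partition into finitely many intervals, with a wall and an admissible function $u$ on each.
Its \emph{cost} from $f$ to $f'$ is
\[
\|u(t_0)-f\|_2+\int\|Lu(t)\|_2\,dt+\sum\|u(t+)-u(t-)\|_2+\|u(t_1)-f'\|_2,
\]
where the sum is over the junctions and the norms are in $L^2(\R)$.
Costs are subadditive under concatenation.
The substitution $(\phi(t),u(t))\mapsto(\phi(-t),\bar u(-t))$ turns a path from $f$ to $f'$ into a path from $\bar f'$ to $\bar f$ with the same cost.
Any smooth Schwartz valued function $u(t)$ on the whole line gives paths with cost arbitrarily close to $\int\|Lu\|_2dt$.
For this we multiply by $\beta(y/R)$ and place the wall at $-3R$, with $R$ large.

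\begin{Lemma}\label{exact}
Let $u$ be a path on $[0,T]$ with cost less than $\eps$.
Then there are a single wall on $[0,T]$ and admissible functions $u_j$ such that $u_j\to\tilde u$ and $Lu_j\to0$ in $L^2([0,T]\times\R)$.
Here $\|\tilde u(t)\|_2=\|u(0)\|_2$ for all $t$, and $\|\tilde u(t)-u(t)\|_2<\eps$ outside a set of times of measure less than $\eps$.
\end{Lemma}

\begin{proof}
At a junction, one of the two limits of $u$ vanishes below the higher of the two walls.
Approximate it by $f\in C_0^\infty$ supported strictly above both walls.
On a short interval around the junction, replace $u$ by $f$ and join the walls smoothly, keeping them negative and below the support of $f$.
The increase in cost is arbitrarily small.
So we may assume there is a single wall.

Put $z=y-\phi(t)$ and $\langle z\rangle=(1+z^2)^{1/2}$, and write
\[
u(t,y)=\exp\Big(i\phi'(t)(z-\langle z\rangle)+\frac i2\int_0^t\phi'^2\Big)q(t,z).
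\]
This conjugates $L$ to $i\del_t-H(t)$, where
\[
H(t)=-\tfrac12\big(\del_z-i\phi'(t)z/\langle z\rangle\big)^2+\phi''(t)(z-\langle z\rangle).
\]
The boundary condition becomes $q=0$ or $\del_zq=0$ at $z=0$.
The operators $H(t)$ are self-adjoint on a fixed domain $\mathcal D\subset H^2(0,\infty)$ and depend smoothly on $t$.
By Kato's theorem \cite{K}, such a family has a unitary propagator, and data in $\mathcal D$ give solutions in $C^1(L^2)\cap C(\mathcal D)$.
Let $\tilde u$ correspond to the solution with data $u(0)$.
Duhamel's formula bounds its distance from the modified path by the cost.
Finally, smooth compactly supported functions satisfying the boundary condition are dense in $H^1(L^2)\cap L^2(\mathcal D)$, and this gives the $u_j$.
\end{proof}

The main point is that a wall can rearrange the part of a wave in $y<0$ at will.

\begin{Proposition}\label{control}
Suppose $f,f'\in L^2(\R)$ have the same norm and agree for $y>0$.
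Then there are paths from $f$ to $f'$ with arbitrarily small cost and duration.
\end{Proposition}

\begin{proof}[Proof of Lemma \ref{model}]
Let $\Phi$ be smooth and positive, with $\Phi=e^{-|y|}$ outside $[-1,0]$.
Put $V=\Phi''/(2\Phi)$, so that $V=\frac12$ outside $[-1,0]$.
For $0\le t\le1$ we have $\|L(e^{itV}\Phi)\|_2\lesssim t$.
So for small $\tau$ there is a path of duration $\tau$ and cost $O(\tau^2)$ from $\Phi$ to $e^{i\tau V}\Phi$, along which $|u|=\Phi$ for $0\le y\le1$.
By Proposition \ref{control} we can continue to $e^{i\tau/2}\Phi$ with additional cost and duration less than $\tau^2$.

Given a large $T$, choose $\tau\ll1/T$ and repeat this cycle until time $T$.
The total cost is $O(T\tau)$.
In Lemma \ref{exact} we then have $\|\tilde u(t)\|_2\lesssim1$, and $\|\tilde u(t)\|_{L^2(0,1)}\gtrsim1$ outside a set of times of measure at most one.

Let $t_0$ be the left end of $K$ and let $\Lambda=T/|K|$.
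Let $\chi$ be a cutoff supported inside $K$ and equal to one on its middle half.
For large $j$, the function
\[
u(t,y)=\chi(t)\Lambda^{1/4}u_j\big(\Lambda(t-t_0),\Lambda^{1/2}y\big)
\]
is admissible for the rescaled wall and satisfies
\[
\|u\|_2+\|Lu\|_2\le C_K,\qquad\int_0^{\Lambda^{-1/2}}\!\!\int_K|u|^2\,dt\,dy\ge c_K,
\]
with constants independent of $T$.
So $\|u(\cdot,y_0)\|_{L^2(K)}^2\ge c_K\Lambda^{1/2}$ for some $y_0>0$.
Translate $u$ and the wall down by $y_0$, divide by $C_K$, and take $T$ large.
\end{proof}

We still have to prove Proposition \ref{control}.
We use the unitary Fourier transform in $y$, and write $F_A(y)=A^{1/2}F(Ay)$.
For $w\in L^2(-\infty,0)$ and $F\in L^2(\R)$, say that $w$ \emph{focuses to} $F$ if the following holds.
For every $h\in L^2(0,\infty)$, every $\eps>0$ and all sufficiently large $A$, there is a path from $w+h$ to $F_A+h$ with cost and duration less than $\eps$.
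This relation is closed under $L^2$ limits of the pair $(w,F)$.
Define a unitary map from $L^2(-\infty,0)$ to $L^2(0,\infty)$ by
\[
\mathcal Iw(\xi)=\xi^{-1}w(-1/\xi).
\]

\begin{Lemma}\label{mirror}
If $\hat F$ vanishes for $\xi<0$ and $|\hat F|=|\mathcal Iw|$ for $\xi>0$, then $w$ focuses to $F$.
\end{Lemma}

\begin{proof}
By density we may assume that $h\in C_0^\infty(0,\infty)$, $w=\rho e^{i\theta_1}$ and $\hat F=e^{i\theta_2}\mathcal I\rho$.
Here $\rho\in C_0^\infty(-R,-r)$ with $0<r<R$, and $\rho,\theta_1,\theta_2$ are real and smooth.
For $t<0$, let
\[
v(t,y)=e^{i\pi/4}|At|^{-1/2}e^{iy^2/2t}\hat F\Big(\frac y{At}\Big).
\]
The formula for the free propagator shows that $v(t)=e^{it\del_y^2/2}(e^{-iy^2/2t}F_A)$.
From this and direct differentiation,
\begin{equation}\label{wkb}
\|v(t)-e^{it\del_y^2/2}F_A\|_2\lesssim A^{-2}|t|^{-1},\qquad\|Lv(t)\|_2\lesssim(At)^{-2}.
\end{equation}

Let $\theta(y)=\theta_1(y)-\theta_2(-1/y)+c_A$, where $c_A\in[0,2\pi)$ will be chosen below.
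For large $A$, the equation
\[
t=-\frac{y^2}{A-2\theta(y)},\qquad-R\le y\le-r,
\]
defines an increasing wall $y=\phi(t)$ on an interval $[t_0,t_1]$ where $|t|\approx A^{-1}$.
Along it,
\[
\frac{y^2}{2t}=\theta(y)-\frac A2,\qquad|At|=y^2+O(A^{-1}),\qquad\frac yt=2\phi'+O(1),\qquad\phi'\approx A.
\]
Therefore $v=e^{i(\pi/4-A/2+c_A)}w+O(A^{-1})$ on the wall.
Choose $c_A$ so that this constant factor is $-1$ in the Dirichlet case and $1$ in the Neumann case.
On the wall we then have, respectively,
\[
v+w=O(A^{-1}),\qquad(\del_y-i\phi')(v+w)=i\phi'(v-w)+O(1)=O(1).
\]
These bounds hold in $C^1$ with respect to $y\in[-R,-r]$, and the left sides vanish near the endpoints.
So $w+v+h$ becomes admissible after we add a term of the form
\[
A^{-1}b(\phi(t))\,\zeta\big(A(y-\phi(t))\big).
\]
Here $b$ is smooth, bounded in $C^1$ and zero near the endpoints, and $\zeta(z)$ is $\beta(z)$ or $z\beta(z)$, respectively.
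Applying $L$ to this term gives a function of size $O(A)$ on a set of width $O(A^{-1})$.
Its contribution to the cost is $O(A^{-1/2})$.
By \eqref{wkb}, the functions $w$, $v$ and $h$ contribute $O(A^{-1})$.

The support of $\hat F$ is a compact subset of $(1/R,1/r)$.
So at time $t_0$, the function $v$ is supported below the wall and the state is $w+h$.
At time $t_1$, the function $w$ is supported below the wall and $v$ above it, so the state is $v(t_1)+h$.
We finish with $e^{it\del_y^2/2}F_A+h$ on $[t_1,0]$, using a distant wall.
By \eqref{wkb} this adds $O(A^{-1})$ to the cost.
\end{proof}

Two such reflections remove the condition on $|\hat F|$.
The first one reshapes the wave by stationary phase, as is done for beams in optics.

\begin{Lemma}\label{shape}
If $\hat F$ vanishes for $\xi<0$ and $\|F\|_2=\|w\|_2$, then $w$ focuses to $F$.
\end{Lemma}

\begin{proof}
Let $m=|\mathcal Iw|$ and $\rho=|\mathcal I^{-1}\hat F|$.
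By density we may assume they are smooth and positive on compact intervals $K_1\subset(0,\infty)$ and $K_2\subset(-\infty,0)$, and zero elsewhere.
Since their norms agree, there is an increasing diffeomorphism $\Theta':K_1\to K_2$ with $\rho(\Theta')^2\Theta''=m^2$.
Define $E^B$ by $\widehat{E^B}=me^{-iB\Theta}$.
By stationary phase, $|(E^B)_B|\to\rho$ at every interior point of $K_2$ as $B\to\infty$.
The norms are equal, so the convergence also holds in $L^2(\R)$.

Given $\eps$ and $h$, fix $B$ and a function $w'$ with $|w'|=\rho$ and $\|(E^B)_B-w'\|_2<\eps$.
By Lemma \ref{mirror}, $w$ focuses to $E^B$.
So for some $A_1$ there is a path from $w+h$ to $w'_{A_1}+h$ with cost and duration less than $2\eps$.
Since $|\mathcal I(w'_{A_1})|=|\widehat{F_{A_1}}|$, Lemma \ref{mirror} shows that $w'_{A_1}$ focuses to $F_{A_1}$.
Concatenating the two paths proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{control}]
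The function $(1+\sqrt z)^{-2}$ is holomorphic in the upper half-plane and bounded there by $(1+|z|)^{-1}$.
Let $F$ be its boundary value, divided by its $L^2$ norm.
By the Paley-Wiener theorem, $\hat F$ vanishes for $\xi<0$.
Use superscripts $\pm$ for restriction to $\pm y>0$.
Then $F^+$ is real and $q=\|F^-\|_2<1$.

Let $m=\|f^-\|_2$.
By Lemma \ref{shape}, $f^-$ focuses to $mF$, which takes us from $f$ to $f^++m(F^+)_{A_1}+m(F^-)_{A_1}$.
Next we focus the last term to $mqF$, taking the sum of the other two as $h$, and we continue in this way.
After $n$ steps, of arbitrarily small total cost and duration, we are within $mq^n$ of $f^++r$, where
\[
r=m\sum_{j=1}^nq^{j-1}(F^+)_{A_j}
\]
is real.

Each step works for all sufficiently large $A_j$, and $\|f'^-\|_2=m$.
So we can use the same numbers $A_j$ to go from $\bar f'$ to within $mq^n$ of $\bar f^++r$.
Reversing this second path leads from within $mq^n$ of $f^++r$ to $f'$.
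Joining the two paths costs at most $2mq^n$, and this tends to zero as $n\to\infty$.
\end{proof}

\end{document}
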